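\documentclass[aps,prl,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Saturation of Dissipation in Periodically Driven Chaotic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To first order in the velocity, the friction exerted by a closed chaotic quantum system dies out beyond the Heisenberg time. We prove in random matrix theory that, when the parameter moves periodically, dissipation ceases in the exact evolution as well. The result holds for the Gaussian orthogonal and unitary ensembles and for every smooth periodic drive, with any fixed amplitude and frequency on the scale set by the level spacing. The mean amplitude for ever crossing $L$ levels decays faster than any power of $L$, uniformly in the size of the matrix. Consequently the energy absorbed by a Fermi sea stays bounded for all times, with moments bounded independently of this size. This establishes the dynamical localization that has been predicted for driven random matrices and closed quantum dots.
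\end{abstract}
\maketitle

A heavy degree of freedom that is coupled to a classically chaotic system loses energy to it steadily, and so experiences friction. Berry and Robbins \cite{BR} found that for a quantum system with a discrete spectrum the friction is zero, to first order in the velocity. Auslaender and Fishman (AF) \cite{AF} worked out in random matrix theory (RMT) how it disappears. The friction on the time scale $t$ is proportional to the integral $I(t)$ of the force-force correlation function. Its average decays like $1/t$ for the Gaussian orthogonal ensemble (GOE) and is zero after the Heisenberg time for the Gaussian unitary ensemble (GUE). As AF point out, this calculation applies only until higher orders in the velocity, or Landau-Zener transitions, set in. Does dissipation also cease in the exact evolution, over unlimited times?

The answer should depend on how the parameter moves. For a steady sweep, Landau-Zener transitions are expected to sustain dissipation \cite{W88,Skv}. For periodic motion, linear response gives a nonzero mean absorption rate, but interference is expected to stop the absorption, as it does for the kicked rotor \cite{FGP}. For driven random matrices this saturation was studied by Wilkinson and Austin \cite{WA} and observed numerically in \cite{MSM}. Basko, Skvortsov and Kravtsov \cite{BSK,SBK} computed the first interference corrections, which describe its onset. The rigorous localization theorems that we know for Floquet operators concern local lattice models with independent disorder \cite{SW,DH,HJS}. They do not apply in RMT, where the levels are strongly correlated, the drive couples all pairs of levels equally, and its norm diverges with the size of the matrix. Here we prove saturation in RMT, with no small parameter.

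Like AF, we use the model of Austin and Wilkinson \cite{AW},
\begin{equation}\label{model}
H(X)=H_1\cos X+H_2\sin X .
\end{equation}
The $N\times N$ matrices $H_{1,2}$ are independent, with density proportional to $\exp(-\beta\Tr H^2/4N)$, where $\beta=1$ for GOE and $\beta=2$ for GUE. We set $\hbar=1$. The spectrum fills $[-2N,2N]$. We fix $\kappa>0$ and call $|E|\le(2-\kappa)N$ the bulk. There the level spacing and the Heisenberg time are of order one, and levels move by a spacing when $X$ changes by about $N^{-1/2}$.

Let $x(t)$ be any smooth real function of period $T$, for instance a harmonic drive. Let $\chi$ be a smooth switching function, equal to $0$ for $t\le0$ and to $1$ for $t\ge T$. The drive is switched on, run for $k\ge0$ periods and switched off:
\begin{equation}
X(t)=N^{-1/2}\chi(t)\,\chi\big((k+2)T-t\big)\,x(t),\qquad 0\le t\le(k+2)T .
\end{equation}
Let $U_k$ be the exact propagator. We denote the levels of $H_1$ by $E_n$, its spectral projections by $P_J$, $P_{\le a}$, etc., and the ensemble average by $\langle\ldots\rangle$.

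Our main result is the following. \emph{For every $p>0$, and every interval $[a,b]$ that meets the bulk and has length at least one,}
\begin{equation}\label{main}
\Big\langle\sup_{k\ge0}\big(\|P_{\ge b}U_kP_{\le a}\|+\|P_{\le a}U_kP_{\ge b}\|\big)\Big\rangle\le \frac{C_p}{(b-a)^p},
\end{equation}
\emph{where $C_p$ depends only on $p$, $\kappa$, $x$ and $\chi$.}

This controls the dissipated energy. Fill the levels up to a bulk energy $E$ with independent fermions. The energy that they absorb satisfies, for every $p\ge1$,
\begin{equation}\label{work}
W_k=\sum_{E_n\le E}\sum_m(E_m-E_n)|(U_k)_{mn}|^2,\qquad \Big\langle\sup_k W_k^{\,p}\Big\rangle\le C_p' .
\end{equation}
Indeed, by unitarity $W_k=\sum|E_m-E|\,|(U_k)_{mn}|^2$, summed over the pairs on opposite sides of $E$. For $L<|E_m-E|\le2L$ the sum over $n$ is bounded by the norms in (\ref{main}) for $[E,E+L]$ or $[E-L,E]$. The number of such $m$ is $O(L)$ in every moment, by (\ref{local}) below. H\"older's inequality and summation over $L=2^j$ give (\ref{work}). Hence the exact friction coefficient, namely the work divided by $\int\dot x^2dt$, is $O(1/k)$. The essential point is uniformity in $N$. The finite size of the matrix alone bounds $W_k$ only by a quantity of order $N^2$.

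The proof has six steps. In (A) and (B) we show that one period couples only nearby levels, and in (C) that the energy axis contains many weak links. In (D) and (E) we combine these links into barriers at all quasienergies. In (F) we exclude resonances across the barriers. Several ideas are borrowed: weak links from Simon and Spencer \cite{SS}, fractional moment bounds from \cite{AM,AENSS}, the two-sided shift of a gas from \cite{Pf,Ri}, and the elimination of double resonances and the counting of localization centers from \cite{DK,GD}.

We begin with notation. Factor $\cos X$ out of (\ref{model}) and absorb it into the time. With $V=H_2/\sqrt N$, the propagators $U_0$ and $U_1$ are then generated by
\begin{equation}
H(t)=H_1+x(t)V ,
\end{equation}
where from now on $x(t)$ stands for one of two smooth pulses of compact support. For large $N$ their durations, and their derivatives of each order, are uniformly bounded. The difference of the durations lies between $T/2$ and $T$, and we call it $T$ again. By periodicity
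\begin{equation}
U_k=U_0F^k,\qquad F=U_0^{-1}U_1 .
\end{equation}
We work in the eigenbasis of $H_1$. There $V$ is a GOE or GUE matrix with off-diagonal variance one, independent of the levels.

The scales $L,\ell,R,r,h,\eta,\mu$ will be sufficiently large powers of two, and $\approx$ means rounding up to such a power. Constants never depend on $N$ or on the scale. The symbol $O(R^{-\infty})$ means a bound $C_qR^{-q}$ for every $q$. The trace and Hilbert-Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$.

Besides the joint density of the levels, we use the local law of Bourgade, Mody and Pain (\cite{BMP}, Theorem 1.1 and the remarks after it). For $g(z)=\Tr(H_1-z)^{-1}$ it states that
\begin{equation}\label{local}
\big\langle|g(z)-m_{\rm sc}(z/N)|^q\big\rangle\le(Cq)^{q/2}y^{-q},\qquad z=e+iy,\quad |e|\le2N,\quad 0<y\le cN,\quad q\ge1 .
\end{equation}
Here $m_{\rm sc}$ is the Stieltjes transform of the semicircle, so $|m_{\rm sc}|\le1$. For $y>cN$ we have trivially $|g|\le1/c$. At most $2y|g(e+iy)|$ levels lie within $y$ of $e$.

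The first step controls the distant levels. The levels are held fixed and only $V$ is random. Put $\delta=1/100$ and $\rho=1+\sup|x(t)|$. Call an energy $e$ \emph{$R$-regular} if $|g(e+iy)|\le y^\delta$ for all powers of two $y\ge R$. Call it \emph{$\eta$-stable} if, for all powers of two $y\ge\eta$ and all complex $|x|\le\rho$, the resolvent $G(x,y)=(H_1+xV-e-iy)^{-1}$ exists and
\begin{equation}\label{stable}
\|G(x,y)-G(0,y)\|\le y^{-5/4}.
\end{equation}
Let $V^R$ be the block of $V$ among the levels with $|E_n-e|\le R$.

\medskip\noindent(A) \emph{Let $e$ be $R$-regular and $R^{1/20}\le\eta\le R$. Conditionally on any value of $V^R$ with $\|V^R\|\le\eta^{2/3}$, the energy $e$ is $\eta$-stable except with probability $O(R^{-\infty})$.}\medskip

An $s\times s$ block of $V$ has norm $O(\sqrt s)$ with Gaussian tails. Hence (A) also shows, without conditioning, that $e$ is $R$-stable except with probability $O(R^{-\infty})$.

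To prove (A), put $e=0$, fix $y\ge\eta$ and let $R'=\max(R,y)$. For $\mu\ge R'$ let $G_\mu$ be the inverse of the restriction of $H_1+xV-iy$ to the levels with $|E_n|>\mu$, and let $G^0_\mu$ be its value at $x=0$. By regularity, at most $2\mu^{1+\delta}$ levels lie in $[-\mu,\mu]$, and $\|G_\mu^0\|_2^2\le2\mu^{\delta-1}$. Comparison with $g(i\mu)$ then gives $|\Tr G^0_\mu|\le5\mu^\delta$. We show by descending induction on $\mu$ that
\begin{equation}\label{ind}
\|G_\mu-G_\mu^0\|\le\mu^{-7/5},\qquad\|G_\mu-G_\mu^0\|_1\le\mu^{-1/3}\qquad\mbox{for }|x|\le\rho_\mu=\rho+\sum_{1\le j\le\log_2\mu}j^{-2}.
\end{equation}
For very large $\mu$ the statement is empty. Assume it for some $\mu$. Then $\|G_\mu\|\le2/\mu$, $\|G_\mu\|_2^2\le C\mu^{\delta-1}$ and $|\Tr G_\mu|\le C\mu^\delta$.

Let $S$ be a set of levels in $[-\mu,\mu]$, and let $Y$ be the block of $V$ that maps $S$ to the levels outside $[-\mu,\mu]$. Its entries are independent standard Gaussians, independent of $G_\mu$. For any fixed matrix $B$, the Hanson-Wright inequality \cite{RV} with a net on the unit sphere gives
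\begin{equation}
\big\langle\|Y^\dagger BY\|^q\big\rangle^{1/q}\le C_q\big(|\Tr B|+|S|^{1/2}\|B\|_2+|S|\,\|B\|\big).
\end{equation}
Apply this to $G_\mu$, $G_\mu^\dagger G_\mu$ and $G_\mu G_\mu^\dagger$ on the circle $|x|=\rho_\mu$. The matrices $Y^\dagger G_\mu Y$, $G_\mu Y$ and $Y^\dagger G_\mu$ are analytic in $x$, so Cauchy's formula bounds their suprema over $|x|\le\rho_{\mu/2}$ at the price of a factor $C\ln^2\mu$. Except with probability $O(\mu^{-\infty})$, we therefore have on this disc
\begin{equation}
\|Y^\dagger G_\mu Y\|\le\mu^{2\delta},\qquad \|G_\mu Y\|,\ \|Y^\dagger G_\mu\|\le\mu^{\delta-1/2}.
\end{equation}
Now adjoin $S$. The Schur complement is $(H_1-iy)_S+xV_{SS}-x^2Y^\dagger G_\mu Y$. Suppose that $|E_n-iy|\ge d$ on $S$ and that $\|V_{SS}\|+\mu^{2\delta}\le v$, with $v/d$ small. By block inversion the enlarged inverse exists. It differs from $(H_1-iy)_S^{-1}\oplus G_\mu$ by a matrix of rank at most $2|S|$ and of norm at most
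\begin{equation}\label{step}
C\big(v/d^2+\mu^{\delta-1/2}/d\big).
\end{equation}

For $\mu>R'$ take $S=\{\mu/2<|E_n|\le\mu\}$. Then $d=\mu/2$, and $v=\mu^{1/2+\delta}$ is admissible except with probability $O(\mu^{-\infty})$. The correction has norm at most $C\mu^{\delta-3/2}$ and trace norm at most $C\mu^{2\delta-1/2}$. This proves (\ref{ind}) for $\mu/2$.

For $\mu=R'$ let $S$ consist of all the remaining levels. If $y\le R$ then $V_{SS}=V^R$. Otherwise $V_{SS}$ differs from $V^R$ by an independent Gaussian matrix, whose norm exceeds $y^{2/3}$ with probability $O(y^{-\infty})$. So we may take $d=y$ and $v=3y^{2/3}$. Then (\ref{ind}) and (\ref{step}) bound the left side of (\ref{stable}) by $Cy^{-4/3}\le y^{-5/4}$. Summing the exceptional probabilities over $\mu$ and $y$ proves (A).

The second step is deterministic and turns stability into dynamics. Let $U(t,t')$ be the propagator of either pulse. Let $f$ be a smooth function whose derivative has compact support, and write $\hat f=f((H_1-e)/\eta)$.

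\medskip\noindent(B) \emph{If $e$ is $\eta$-stable then}
\begin{equation}\label{comm}
\|[U(t,t'),\hat f]\|\le C_f\eta^{-1/4}.
\end{equation}
\emph{Moreover, for $|a-e|\le\eta$ and for each of $U=U_0,U_1,F$,}
\begin{equation}\label{band}
\|P_{\ge a+\eta}UP_{\le a}\|+\|P_{\le a}UP_{\ge a+\eta}\|=O(\eta^{-\infty}).
\end{equation}

Again put $e=0$. For the real values of $x$ that occur in the pulses, Cauchy's formula gives $\|\partial_x^jG(x,y)\|\le C_jy^{-5/4}$ for $j\ge1$. For $j=1$ the resolvent identity extends this to all real $y\ge\eta$. Hence the operator
\[
A(t)=\arctan(H(t)/\eta)=\int_\eta^\infty\re G(x(t),y)\,dy
\]
satisfies $\|\dot A\|\le C\eta^{-1/4}$. It commutes with $H(t)$, so $d(U^\dagger AU)/dt=U^\dagger\dot AU$. Therefore $\|[U(t,t'),\arctan(H_1/\eta)]\|\le C\eta^{-1/4}$. Since $f\circ\tan$ is smooth on $[-\pi/2,\pi/2]$, its Fourier representation gives (\ref{comm}).

For (\ref{band}) we treat time as a coordinate, following Howland \cite{How}. On $L^2({\mathbb R};{\mathbb C}^N)$ let $D=i\partial_t$ and ${\cal R}=(D+i-H(t))^{-1}$. Then $\|{\cal R}\|\le1$ and
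\[
({\cal R}\Phi)(t)=-i\int_{-\infty}^te^{t'-t}\,U(t,t')\Phi(t')\,dt' .
\]
Let the pulse occupy $[0,T']$. Choose smooth functions $\zeta_-$ and $\zeta_+$, supported in $(-1,0)$ and $(T',T'+1)$, with $\int e^{\mp t}\zeta_\pm\,dt=1$. For $\Phi_-=\zeta_-e^{-iH_1t}\phi_-$ and $\Phi_+=\zeta_+e^{-iH_1(t-T')}\phi_+$ one finds
\[
(\Phi_+,{\cal R}\Phi_-)=-i\,(\phi_+,U(T',0)\phi_-).
\]
Up to $O(\eta^{-\infty})$, the frequencies of $\Phi_\pm$ lie within $\eta/8$ of the energies of $\phi_\pm$. It therefore suffices to show that, for $|\nu_0|\le3\eta$,
\begin{equation}\label{CT}
\|{\bf 1}(D\ge\nu_0+\eta/4)\,{\cal R}\,{\bf 1}(D\le\nu_0)\|=O(\eta^{-\infty}),
\end{equation}
together with the mirror estimate, whose proof is the same. These give (\ref{band}) for $U_0$ and $U_1$ with a gap of only $\eta/2$. The claim for $F$ follows by splitting at $a+\eta/2$.

Let $\Phi$ be normalized, with frequencies below $\nu_0$, and put $\Psi={\cal R}\Phi$. Define
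\[
u_\pm=(H\pm i\eta)\Psi=(D+i\pm i\eta)\Psi-\Phi .
\]
Then $u_+=\Theta u_-$, where $\Theta(t)=1+2i\eta G(x(t),\eta)$ is unitary. For a bounded real function $w$ that vanishes below $\nu_0$ it follows that
\begin{equation}\label{agmon}
4\eta\,(\Psi,w(D)\Psi)=(u_+,w(D)u_+)-(u_-,w(D)u_-)=(u_+,[w(D),\Theta]u_-).
\end{equation}
In frequency space the commutator has the kernel $(w(\nu)-w(\nu'))\,\tilde\Theta(\nu-\nu')$. Here $\tilde\Theta$ is the Fourier transform of $\Theta(t)-\Theta(-\infty)$, and $\|\tilde\Theta(\nu)\|\le C_j\eta^{-1/4}(1+|\nu|)^{-j}$ for every $j$.

Fix an integer $q$ and put $\lambda=\eta/8q$. For $\nu_1\in[\nu_0,\nu_0+\eta/4]$ let $w$ rise linearly from $0$ to $1$ on $[\nu_1+\lambda,\nu_1+2\lambda]$ and be constant on either side. Put $Z=[\nu_1,\nu_1+3\lambda]$. By the Schur test, the pairs $\nu,\nu'\in Z$ contribute to (\ref{agmon}) at most $C\eta^{-1/4}\lambda^{-1}\eta^2\|{\bf 1}_Z(D)\Psi\|^2$. Any other pair with $w(\nu)\ne w(\nu')$ has $|\nu-\nu'|\ge c_q(\eta+|\nu|+|\nu'|)$, so these pairs contribute $O(\eta^{-\infty})$. Thus
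\[
\|{\bf 1}(D\ge\nu_1+2\lambda)\Psi\|^2\le C_q\eta^{-1/4}\|{\bf 1}(D\ge\nu_1)\Psi\|^2+O(\eta^{-\infty}).
\]
We iterate this $q$ times. As $q$ is arbitrary, (\ref{CT}) and (B) follow.

We shall need one consequence of (\ref{comm}). Let $F'$ be obtained by replacing $H_1$ with $H_1+\Xi$, where $\Xi$ is real and diagonal. Let $\sigma$ be a real number with $(\Xi-\sigma)\hat f=0$, and let $P$ be a diagonal projection with $\hat fP=P$. Adding the constant $\sigma$ to $H_1$ multiplies $F$ by $e^{-i\sigma T}$. Duhamel's formula and (\ref{comm}) therefore give
\begin{equation}\label{cov}
\|(e^{i\sigma T}F'-F)P\|+\|P(e^{i\sigma T}F'-F)\|\le C_f\|\Xi-\sigma\|\,\eta^{-1/4}.
\end{equation}
In words, a rigid shift of the nearby levels acts locally as a phase.

The third step produces weak links. Let $\tau(e)=\sum|F_{mn}|$, summed over all ordered pairs with one level at or below $e$ and the other above it. Fix $\eps>0$, to be chosen in step (E), and call $e$ a \emph{link} if $\tau(e)\le\eps$. Fix also a bulk energy $E$ and a scale $L\le L_*\approx\sqrt N$, and put $\ell\approx L^{1/100}$. We call a configuration $\omega=(\{E_n\},V)$ \emph{typical} if the following hold in the range $|e-E|\le10L$:
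\begin{enumerate}
\item[(i)] $|g(e+iy)|\le C_0$ for all real $y\ge\ell^{1/2}$, where $C_0$ is a large absolute constant;
\item[(ii)] every integer $e$ is $(\ell/4)$-stable;
\item[(iii)] every interval of length $\ell$ contains a link.
\end{enumerate}

\noindent(C) \emph{The configuration is typical except with probability $O(L^{-\infty})$.}\medskip

Property (i) follows from (\ref{local}), by a union bound over integers $e$ and powers of two $y$, and from $|g'|\le|g|/y$. Property (ii) then follows from (A). For (iii) we fix levels that satisfy (i) and make three observations.

First, let $\tau_h(e)$ be the part of $\tau(e)$ in which both levels lie within $h$ of $e$. If $e$ is $h$-regular and $h$-stable, summing (\ref{band}) over the scales $\eta\ge h$ gives
\begin{equation}\label{tail}
\tau(e)-\tau_h(e)=O(h^{-\infty}).
\end{equation}

Second, near $e$ the matrix $F$ depends little on the distant entries of $V$. Let $e$ be $R$-regular, and let $\bar F$ be the average of $F$ at fixed $V^R$. If $\|V^R\|\le R^{2/3}$, and $E_m$ and $E_n$ lie within $R/2$ of $e$, then
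\begin{equation}\label{poinc}
\big\langle|F_{mn}-\bar F_{mn}|^q\,\big|\,V^R\big\rangle^{1/q}\le C_qR^{-1/4}.
\end{equation}
To see this, vary $V$ in a direction $B$ with $B^R=0$. The derivative of $F_{mn}$ is a time integral of terms $\pm ix(t)(\phi,B\phi')$, where $\phi$ and $\phi'$ arise from $|m\rangle$ and $|n\rangle$ by at most two propagators. If $e$ is $R$-stable, (\ref{comm}) shows that both vectors have norm $O(R^{-1/4})$ outside $[e-R,e+R]$. The gradient of $F_{mn}$ is then $O(R^{-1/4})$, and it is always bounded. Now (\ref{poinc}) follows from (A) and the Gaussian inequality $\|\varphi-\langle\varphi\rangle\|_{L^q}\le C_q\|\nabla\varphi\|_{L^q}$ \cite{Pis}.

Third, links have positive probability. For each $r_0$ there is $\pi_0>0$, independent of $N$ and of the levels, such that
\begin{equation}\label{pos}
\Pr\big(\tau(e)\le\eps/2\big)\ge\pi_0\qquad\mbox{if $e$ is $r_0$-regular.}
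\end{equation}
Take a large constant $r$ and $h\approx r^{1/20}$. Condition on a value of $V^r$ with $\|V^r\|\le1/r$. The probability of this event is bounded below in terms of $r$ alone, since the block has dimension at most $2r^{1+\delta}$. If $V^r=0$ then $\bar F$ is diagonal, because reversing the sign of a basis vector preserves the conditional law of $V$. By Duhamel's formula the off-diagonal entries of $\bar F$ are thus $O(1/r)$ on our event. By (\ref{poinc}) the conditional mean of $\tau_h$ is at most $Ch^{2+2\delta}r^{-1/4}$, which tends to zero as $r$ grows. By (A), the bound (\ref{tail}) holds with conditional probability tending to one. This proves (\ref{pos}).

We can now prove (iii). It is enough to treat each of $O(L)$ fixed intervals of length $\ell/2$. In such an interval place at least $cR$ pieces of length $R\approx\ell^{1/2}$, separated by $3R$. The function $\re\sqrt{-ig}$ is harmonic and lies between $|g|^{1/2}/\sqrt2$ and $|g|^{1/2}$. By the Poisson formula and (i), for $y\le R$ the mean of $|g(e+iy)|^{1/2}$ over a piece is at most $C$. So the fraction of a piece that is not $r_0$-regular is at most $C\sum_{y\ge r_0}y^{-\delta/2}$, summed over powers of two. This is less than one for a suitable constant $r_0$. Choose an $r_0$-regular point in each piece.

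At each chosen point let $\bar\tau$ be $\tau_h$, with $h\approx R^{1/20}$, computed from the average $\bar F$ at fixed $V^R$. The numbers $\bar\tau$ are independent, since they depend on disjoint blocks of $V$. By (A), (\ref{tail}) and (\ref{poinc}), except with probability $O(L^{-\infty})$ they all satisfy
\[
|\tau-\bar\tau|\le Ch^{2+2\delta}R^{-1/5}+O(h^{-\infty})\le\eps/4 .
\]
By (\ref{pos}), each of them is at most $3\eps/4$ with probability at least $\pi_0/2$. So the probability that no chosen point is a link is at most $(1-\pi_0/2)^{cR}+O(L^{-\infty})$. This completes (C).

Weak links alone do not localize, since a periodic array of them still has bands. The fourth step supplies the required randomness, by showing that distant groups of levels can be shifted separately at a small cost. Let $\xi_1,\ldots,\xi_M$ be smooth functions with disjoint supports, $0\le\xi_i\le1$ and $|\xi_i'|\le1/2$. For $s\in[-1,1]^M$ put $\xi^s=\sum_is_i\xi_i$. Let $\omega^s$ be obtained from $\omega$ by keeping $V$ and replacing each level by its preimage under $e\mapsto e+\xi^s(e)$. Define
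\[
q_{mn}=\frac{\xi^s(E_m)-\xi^s(E_n)}{E_m-E_n},\qquad q_{nn}=(\xi^s)'(E_n).
\]

\noindent(D) \emph{Let ${\cal B}$ be an event on which $\sum_{m,n}q_{mn}^2\le\Lambda$ for all $s$. Suppose that for every $\omega$ the set ${\cal S}=\{s:\omega^s\in{\cal B}\}$ fills a fraction at most $\theta$ of the cube. Then $\Pr({\cal B})\le e^{\Lambda+1}\theta$.}\medskip

The density of the levels is proportional to $\prod_{m<n}|E_m-E_n|^\beta\exp(-\beta\sum_nE_n^2/4N)$. A change of variables gives $\Pr(\omega^s\in{\cal B})=\langle{\bf 1}_{\cal B}\,j_s\rangle$, where $j_s$ is the ratio of densities times the Jacobian. The terms odd in $s$ cancel in the product
\[
j_sj_{-s}=\prod_{m<n}(1-q_{mn}^2)^\beta\prod_n(1-q_{nn}^2)\,\exp\Big(-\frac{\beta}{2N}\sum_n\xi^s(E_n)^2\Big),
\]
which is at least $e^{-2\Lambda-1}$ on ${\cal B}$. Thus $(j_s+j_{-s})/2\ge e^{-\Lambda-1}$ there, and averaging over $s$ proves (D).

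For a single bump of width $R$ centered at $c$ we have $|q_{mn}|\le C/(R+|E_m-c|+|E_n-c|)$, and $q_{mn}=0$ unless one of the two levels lies in the bump. If $R\ge\ell$ and $|c-E|\le10L$, property (i) therefore allows $\Lambda=C$. For $M$ such bumps it allows $\Lambda=CM$, since a pair of levels meets at most two of them. For a smooth step it allows $\Lambda=C\ln N$.

The fifth step builds barriers for all the eigenvectors at once.

\medskip\noindent(E) \emph{Let $K\ge1$, and let $J\subset[E-7L,E+7L]$ be an interval of length $L/10$. Except with probability $O(L^{-\infty})$, every normalized eigenvector $\psi$ of $F$ satisfies $\|P_{J'}\psi\|\le L^{-K}$ for some interval $J'\subset J$ of length $\ell$.}\medskip

We first record a fractional moment bound. For a contraction $F_0$ and arbitrary matrices $B_1,B_2$, with the normalized measure on the unit circle,
\begin{equation}\label{frac}
\oint\|B_1(z-F_0)^{-1}B_2\|^{1/2}\le C\big(\|B_1\|_2\|B_2\|_2\big)^{1/2}.
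\end{equation}
Indeed, $(u,z(z-F_0)^{-1}u)$ has nonnegative real part for $|z|>1$ and equals $\|u\|^2$ at infinity. The mean value property of its square root, followed by polarization, gives $\oint|(u,(z-F_0)^{-1}u')|^{1/2}\le C(\|u\|\,\|u'\|)^{1/2}$. Take $u=B_1^\dagger v$ and $u'=B_2v'$ with independent standard complex Gaussian vectors $v,v'$. Since $\langle|(v,Bv')|^{1/2}\rangle\ge c\|B\|^{1/2}$ for every $B$, averaging gives (\ref{frac}).

Put $M=\lceil K\ln L\rceil$ and $R\approx\sqrt L$. Choose integers $c_1,\ldots,c_M$ such that the intervals $[c_i-3R,c_i+3R]$ are disjoint and lie in $J$. Let $\xi_i$ be a bump supported in the $i$th interval and equal to one within $2R$ of $c_i$.

Consider a typical configuration and one center $c_i$. For $j=1,\ldots,M+1$ choose a link on each side of $c_i$, at a distance between $(2j-1)\ell$ and $2j\ell$. Let $Q_j$ project on the levels between these two links. Define
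\begin{equation}
A_j=Q_jF(1-Q_j),\qquad\Gamma_j(z)=(z-Q_jFQ_j)^{-1}Q_j,\qquad\gamma_j(z)=\big\|\,|A_j|^{1/2}\,\Gamma_{j+1}(z)\,|A_{j+1}^\dagger|^{1/2}\big\| ,
\end{equation}
where $|A|=(A^\dagger A)^{1/2}$. Then $\|A_j\|_1\le2\eps$, and $Q_j$ has rank at most $CM\ell$. Call a point $z$ of the unit circle \emph{blocked} at $c_i$ if
\[
\sum_{j=1}^M\gamma_j(z)^{1/2}\le M/8\qquad\mbox{and}\qquad\max_j\|\Gamma_j(z)\|\le\ell^2 .
\]
By (\ref{frac}) and Markov's inequality, the other points have measure at most $C\sqrt\eps+CM^{3/2}\ell^{-1/2}$. For large $L$ this is at most $2C\sqrt\eps$.

Fix $z_0$ on the circle. Let ${\cal B}$ be the event that the configuration is typical and that some eigenvector, with eigenvalue within $1/L$ of $z_0$, violates (E). To apply (D), suppose that ${\cal S}$ contains a point $s^0$. Construct the objects above for $\omega^{s^0}$, and write $F$ for its operator. Let $s\in{\cal S}$, with operator $F^s$ and violating eigenvector $\psi$. In passing from $\omega^{s^0}$ to $\omega^s$ no level moves by more than $2$, and those within $R$ of $c_i$ move by exactly $\sigma=s_i^0-s_i$. We claim that $z=e^{i\sigma T}z_0$ is not blocked at $c_i$.

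Suppose that it is. Let primes denote the quantities formed with the same $Q_j$ from $F'=e^{i\sigma T}F^s$, at its eigenvalue $z'$ on $\psi$. We have $|z'-z|\le1/L$, and (\ref{cov}) gives $\|Q_{M+1}(F'-F)\|\le CL^{-1/8}$. Hence $\|\Gamma_j'\|\le2\ell^2$. Positive matrices satisfy $\|B_1^{1/4}-B_2^{1/4}\|\le\|B_1-B_2\|^{1/4}$ \cite{Bh}, so
\[
|\gamma_j'-\gamma_j|\le C\big(\ell^2L^{-1/32}+\ell^4L^{-1/8}\big)\to0 .
\]
Therefore $\sum_j(\gamma_j')^{1/2}\le M/4$. By the inequality of the arithmetic and geometric means, $\gamma_1'\cdots\gamma_j'\le(M/4j)^{2j}$. This is at most $e^M$ for every $j$, and equals $16^{-M}$ for $j=M$.

The eigenvalue equation reads $Q_j\psi=\Gamma_j'A_j'\psi$. Put $\alpha_j=\|\,|A_j'|^{1/2}\psi\|$ and split $\psi$ with $Q_{j+1}$. Any matrix can be written as $A=|A^\dagger|^{1/2}Y|A|^{1/2}$ with $\|Y\|\le1$. Hence
\begin{equation}
\alpha_j\le\gamma_j'\alpha_{j+1}+\|Q_jF'(1-Q_{j+1})\|^{1/2}.
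\end{equation}
The last term is $O(L^{-\infty})$ by (\ref{band}), because $\omega^s$ is typical too. Since $\alpha_{M+1}\le1$ and $e^M\le eL^K$, iteration gives
\[
\|Q_1\psi\|\le2\ell^2\alpha_1\le2\ell^2\,16^{-M}+O(L^{-\infty})\le L^{-K}.
\]
But $Q_1$ contains all the levels of $\omega^s$ within $\ell/2$ of $c_i$. This contradicts the choice of $\psi$ and proves the claim.

Thus on ${\cal S}$ each coordinate $s_i$ is confined to a set of measure $C\sqrt\eps$. Now (D) gives $\Pr({\cal B})\le(C_1\sqrt\eps)^M$, where $C_1$ depends only on $T$ and $C_0$. We fix $\eps$ by $C_1\sqrt\eps=e^{-2}$, so that $\Pr({\cal B})\le L^{-2K}$. By (C) and a union bound over $O(L)$ points $z_0$, the conclusion of (E) fails with probability $O(L^{-K})$. This conclusion gets stronger as $K$ grows, so the probability is in fact $O(L^{-\infty})$.

The last step excludes resonances. Divide $(E-6L,E+6L]$ into twelve half-open cells of length $L$. When $L=L_*$, add the two remaining half-lines as further cells.

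\medskip\noindent(F) \emph{Let $K\ge1$. Except with probability $O(L^{-\infty})$, no normalized eigenvector of $F$ has norm at least $L^{-K}$ on each of two non-adjacent cells.}\medskip

Suppose that $F\psi=z\psi$ and that $\psi$ has such norms on the cells $I_1$ and $I_2$. Apply (E), with exponent $2K$, to the intervals of length $L/10$ just outside their finite ends. Cut $\psi$ at the midpoints of the resulting intervals $J'$. By (\ref{band}), the projection $P$ on either piece satisfies $\|(F-z)P\psi\|=\|[F,P]\psi\|\le CL^{-2K}$. So there are unit vectors $\phi_i$, supported within $L/10$ of $I_i$, with
\begin{equation}\label{quasi}
\|(F-z)\phi_i\|\le CL^{-K},\qquad i=1,2 .
\end{equation}
Let ${\cal B}$ now be the event that the configuration is typical and that such $z,\phi_1,\phi_2$ exist.

We apply (D) with one function $\xi$, equal to one within $0.3L$ of $I_1$ and to zero at distances beyond $0.6L$. A step occurs only for $L=L_*$, so we can take $\Lambda=C\ln L$. Fix $\omega$ with ${\cal S}$ nonempty, and let $P_i$ project on its levels within $L/10+1$ of $I_i$. These projections have rank at most $L^2$, and their ranges contain the $\phi_i$ for every $s\in{\cal S}$. Between $\omega^s$ and $\omega^{s'}$ the levels move by $s-s'$ near $I_1$, not at all near $I_2$, and by at most $2|s-s'|$ anywhere. Put
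\[
B_1(s)=e^{-isT}P_1F^sP_1,\qquad B_2(s)=P_2F^sP_2 .
\]
By (\ref{cov}) with $\eta=L$, for $s,s'\in{\cal S}$,
\begin{equation}\label{lip}
\|B_i(s)-B_i(s')\|\le CL^{-1/4}|s-s'| .
\end{equation}

As $F$ is normal, (\ref{quasi}) also holds for $F^\dagger-\bar z$. So the four Hermitian matrices $\re B_1$, $\im B_1$, $\re B_2$, $\im B_2$, acting on the ranges of the $P_i$, have eigenvalues within $CL^{-K}$ of the real and imaginary parts of $e^{-isT}z$ and of $z$, respectively. Label $s\in{\cal S}$ by the positions of these four eigenvalues in the ordered spectra. There are at most $L^8$ labels. If $s$ and $s'$ have the same label, Weyl's inequality and (\ref{lip}) give
\[
|e^{-isT}-e^{-is'T}|\le CL^{-K}+CL^{-1/4}|s-s'| .
\]
If also $|s-s'|\le1/T$, this forces $|s-s'|\le CL^{-K}$. Hence ${\cal S}$ has measure at most $CL^{8-K}$. By (D), $\Pr({\cal B})=O(L^{C_2-K})$ with $C_2$ independent of $K$. Since the conclusion of (F) gets stronger as $K$ grows, this proves (F).

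It remains to assemble (\ref{main}). Fix $K\ge3$ and an orthonormal eigenbasis of $F$. Except with probability $O(L^{-\infty})$, property (i) and the conclusion of (F) hold at every scale $L'$ from $L$ to $L_*$. Say that $\psi$ is \emph{present} at scale $L'$ if its norm is at least $L'^{-K}$ on one of the two cells next to $E$. It is then present at all larger scales. By (F) at these scales, its norm outside $[E-2L',E+2L']$ is $O(L'^{-K})$. So by (i) at most $CL'$ basis vectors are present at scale $L'$. Grouping the vectors by the first scale at which they are present, we get
\begin{equation}\label{count}
\sum_\psi\|P_{(E-L',E+L']}\psi\|\le CL'+C\sum_{L''\ge L'}L''^{\,1-K}+2NL_*^{-K}\le CL' .
\end{equation}
For two non-adjacent cells at scale $L'$ it follows from (F) that
\[
\sum_\psi\|P_{I_1}\psi\|\,\|P_{I_2}\psi\|\le CL'^{\,2-K}.
\]
Here we used (\ref{count}) at scale $8L'$ or, if $8L'>L_*$, simply $N\le CL'^2$.

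Any two energies, one at most $E$ and the other above $E+L$, lie in non-adjacent cells at some scale between $L$ and $L_*$. Expanding $F^k$ in eigenvectors and summing over the scales, we obtain
\begin{equation}
\sup_k\big(\|P_{>E+L}F^kP_{\le E}\|+\|P_{\le E}F^kP_{>E+L}\|\big)\le CL^{2-K}.
\end{equation}
To pass to $U_k=U_0F^k$, split $[a,b]$ at its midpoint, and use this bound on one half and (\ref{band}) on the other. With $\kappa/2$ in place of $\kappa$, this proves (\ref{main}) for $b-a\le\sqrt N$. Shrinking the interval can only increase the norms, so the case $b-a\le10N$ follows by enlarging $p$. For longer intervals both norms vanish unless $\|H_1\|\ge(b-a)/2$, which has probability at most $Ce^{-c(b-a)}$. This also covers bounded $N$, and bounded lengths are absorbed in $C_p$. The proof of (\ref{main}) is complete.

We have shown that for periodic motion the disappearance of friction, which AF found to first order and for limited times, is a property of the exact dynamics of (\ref{model}) at all times. It survives multiphoton resonances and Landau-Zener transitions, and it holds for GOE as well as for GUE. A closed quantum dot described by this model therefore absorbs only a bounded number of level spacings of energy from a periodic drive, as long as its evolution is coherent. Because the proof relies on rare weak links, the constants are very large. It does not give the dependence of the saturation energy on amplitude and frequency, for which the theory of \cite{BSK,SBK} remains the guide. Nor does it cover aperiodic motion, dephasing or the symplectic ensemble.

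\begin{thebibliography}{99}
\bibitem{BR} M. V. Berry and J. M. Robbins, Proc. R. Soc. London A {\bf 442}, 659 (1993).
\bibitem{AF} O. M. Auslaender and S. Fishman, Phys. Rev. Lett. {\bf 84}, 1886 (2000); chao-dyn/9910007.
\bibitem{W88} M. Wilkinson, J. Phys. A {\bf 21}, 4021 (1988).
\bibitem{Skv} M. A. Skvortsov, Phys. Rev. B {\bf 68}, 041306 (2003); cond-mat/0211200.
\bibitem{FGP} S. Fishman, D. R. Grempel and R. E. Prange, Phys. Rev. Lett. {\bf 49}, 509 (1982).
\bibitem{WA} M. Wilkinson and E. J. Austin, Phys. Rev. A {\bf 46}, 64 (1992).
\bibitem{MSM} M. Machida, K. Saito and S. Miyashita, nlin/0207038.
\bibitem{BSK} D. M. Basko, M. A. Skvortsov and V. E. Kravtsov, Phys. Rev. Lett. {\bf 90}, 096801 (2003); cond-mat/0212032.
\bibitem{SBK} M. A. Skvortsov, D. M. Basko and V. E. Kravtsov, JETP Lett. {\bf 80}, 54 (2004); cond-mat/0404632.
\bibitem{SW} A. Soffer and W.-M. Wang, math/0209091.
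\bibitem{DH} R. Ducatez and F. Huveneers, arXiv:1607.07353.
\bibitem{HJS} E. Hamza, A. Joye and G. Stolz, arXiv:0903.0028.
\bibitem{AW} E. J. Austin and M. Wilkinson, Nonlinearity {\bf 5}, 1137 (1992).
\bibitem{SS} B. Simon and T. Spencer, Commun. Math. Phys. {\bf 125}, 113 (1989).
\bibitem{AM} M. Aizenman and S. Molchanov, Commun. Math. Phys. {\bf 157}, 245 (1993).
\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker and G. Stolz, Invent. Math. {\bf 163}, 343 (2006).
\bibitem{Pf} C.-E. Pfister, Commun. Math. Phys. {\bf 79}, 181 (1981).
\bibitem{Ri} T. Richthammer, Commun. Math. Phys. {\bf 274}, 81 (2007).
\bibitem{DK} H. von Dreifus and A. Klein, Commun. Math. Phys. {\bf 124}, 285 (1989).
\bibitem{GD} F. Germinet and S. De Bi\`evre, Commun. Math. Phys. {\bf 194}, 323 (1998).
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Commun. Math. Phys. {\bf 390}, 1017 (2022); arXiv:2103.06841.
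\bibitem{RV} M. Rudelson and R. Vershynin, Electron. Commun. Probab. {\bf 18}, no. 82 (2013).
\bibitem{How} J. S. Howland, Math. Ann. {\bf 207}, 315 (1974).
\bibitem{Pis} G. Pisier, in {\it Probability and Analysis}, Lecture Notes in Mathematics {\bf 1206} (Springer, Berlin, 1986), p. 167.
\bibitem{Bh} R. Bhatia, {\it Matrix Analysis} (Springer, New York, 1997), Sec. X.1.
\end{thebibliography}

\end{document}
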